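\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{times}
\usepackage{url}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Fitt}{\mathrm{Fitt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\inn}{\mathrm{inn}}
\newcommand{\nc}{\mathrm{nc}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
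\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fis}{\leq_f}

\begin{document}

\title[Deciding isomorphism of arithmetic groups]{Deciding isomorphism
of arithmetic groups and of lattices in Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the isomorphism problem for arithmetic groups is
decidable. More generally, there is an algorithm that accepts finite
presentations of two groups commensurable with lattices in connected
Lie groups, and decides whether they are isomorphic. No restriction is
placed on the radical, the rank, the dimension, or torsion. The
algorithm also computes a finite generating set of the automorphism
group. One consequence is that homeomorphism of closed manifolds
$\Gamma\backslash L/K$ is decidable in dimensions at least five.
\end{abstract}

\maketitle

Grunewald and Segal \cite{GSI} showed that the orbit problem for an
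arithmetic group is decidable in every rational representation, and
thereby solved the conjugacy problem for these groups. For arithmetic
subgroups of $\SL(n,\Q)$, $n>2$, Detinko, Flannery, and Hulpke
\cite{DFH} used the congruence subgroup property to obtain practical
algorithms for membership, subnormality, and orbits. In all of these
problems the ambient algebraic group is part of the input.

The last of Dehn's three problems has no ambient group: it asks whether
two groups are abstractly isomorphic. As far as we know, it has
remained open for arithmetic groups; see \cite{Miller} for a survey of
decision problems in this and neighboring classes. We solve it in a
larger class.

Let $\mathcal L$ be the class of groups that have a finite index
subgroup which, modulo a finite normal subgroup, is isomorphic to a
lattice in a connected Lie group. Each arithmetic subgroup of a linear
algebraic $\Q$-group is in $\mathcal L$ \cite[Theorem~9.4]{BHC}. So are
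all polycyclic-by-finite groups \cite[Theorem~4.28]{Rag}, all
non-arithmetic lattices of rank one, and all lattices in Lie groups with
finitely many components. The groups in $\mathcal L$ are finitely
presented.

\begin{maintheorem}
There is an algorithm that accepts finite presentations of groups
$\Gamma_1,\Gamma_2\in\mathcal L$, decides whether they are isomorphic,
and finds an isomorphism if there is one. It also computes a finite
generating set of $\Aut(\Gamma_1)$.
\end{maintheorem}

The input is just the two presentations. An arithmetic group may be
given by generating matrices instead (Corollary~\ref{Matrices}).

Several cases of the decision problem were known. Grunewald and Segal
\cite{GSII} solved it for nilpotent groups, and Segal \cite{Segal} for
polycyclic-by-finite groups. Cocompact lattices of rank one are covered
by the work of Sela \cite{Sela} and Dahmani and Guirardel \cite{DG} on
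hyperbolic groups. Dahmani and Touikan \cite{DT} treated groups that are
hyperbolic relative to nilpotent subgroups.

The general case does not follow from a comparison of finite quotients,
since non-isomorphic arithmetic groups can have the same finite
quotients \cite{Aka}. Nor does it follow from strong rigidity, which
fails when there is a radical or a Fuchsian factor. Moreover, slightly
different classes behave badly. Isomorphism is undecidable for finitely
presented subgroups of $\SL(n,\Z)$ when $n$ is large \cite{Bridson}, and
for extensions of free abelian groups by free groups \cite{Levitt}.

Our algorithm has three parts. First, we decide whether two extensions
with polycyclic-by-finite kernel are isomorphic over a given
identification of their quotients, which may be arbitrary finitely
presented groups. The reduction of an isomorphism problem to an orbit
problem goes back to \cite{GSII,Segal}; here the arithmetic group acts
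on the Schreier data of the extension. Second, we list the isomorphisms
between two rigid lattices. As in the homeomorphism algorithm for
hyperbolic $3$-manifolds (see \cite{Kuperberg}), we search for a
geometric structure and then apply strong rigidity. The search is made
possible by a semialgebraic certificate that exists for lattices of
every rank. Third, we show that a Fuchsian factor either receives a
canonical hyperbolic structure from its action on the radical, or is so
loosely attached that a finite index subgroup of its automorphisms
extends. Thus only finitely many identifications of the quotients need
to be tested.

Section~\ref{Background} fixes conventions and lists the results that we
quote. Section~\ref{Extensions} deals with extensions, and
Section~\ref{Semisimple} with semisimple lattices. In
Section~\ref{Structure} we compute the structure of a group in
$\mathcal L$ from its presentation and analyze the Fuchsian factors.
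The algorithm and its applications are in Section~\ref{Algorithm}.

\section{Lattices and algorithms: background}\label{Background}

\subsection{Preliminaries}

We write $A\fis B$ if $A$ is a finite index subgroup of $B$, and
abbreviate `polycyclic-by-finite' to PF. The Fitting subgroup of a PF
group $K$ is $\Fitt(K)$. Conjugation $y\mapsto xyx^{-1}$ is denoted
$\inn(x)$. The field of real algebraic numbers is $\A$.

Unless matrices are mentioned, a group is given by a finite
presentation, its elements by words, and a homomorphism by the images of
the generators. We can enumerate the valid equations between words, the
finite index subgroups of a group (with coset tables and presentations),
and the isomorphisms between two groups. An object is found
\emph{by search} if it is known to occur in an effectively enumerable
list and can be recognized there.

\begin{lemma}\label{Schreier}
Suppose that $B$ is given by finitely many generators, $B_0\fis B$, and
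membership of words in $B_0$ is decidable. Then we can compute a
transversal for $B_0$ in $B$ and a finite generating set of $B_0$.
\end{lemma}
\begin{proof}
Starting from $B_0$, multiply cosets by the generators and their
inverses until no new coset appears. Then take Schreier generators.
\end{proof}

No bound on $|B:B_0|$ is needed in this lemma.

\subsection{Known algorithms}

We use the following results.
\begin{itemize}
\item[(A1)] Let $\mathbf J\leq\GL(n,\mathbb C)$ be an algebraic
$\Q$-group given by equations, with an explicit rational representation
over $\Q$. We can compute a finite generating set of $\mathbf J(\Z)$.
Given two rational vectors, we can decide whether they are in the same
$\mathbf J(\Z)$-orbit, and if so find an element that maps one to the
other \cite[Algorithms A and B]{GSI}.
\item[(A2)] The finite presentations of PF groups can be enumerated. In
a PF group we can test membership, compute presentations of subgroups,
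and compute the Fitting subgroup. A presentation of a PF subgroup of
$\GL(n,\Z)$ can be computed from generators \cite{BCRS}. For finitely
generated nilpotent groups we can test isomorphism, and compute the
torsion subgroup and the Mal'cev completion \cite{GSII}.
\item[(A3)] Isomorphism of hyperbolic groups is decidable, and a finite
generating set of the automorphism group can be computed \cite{DG}.
Simultaneous conjugacy of tuples in a torsion-free hyperbolic group is
decidable \cite{BH}.
\item[(A4)] First-order statements about $\R$ with coefficients in $\A$
are decidable, and they hold in $\R$ if and only if they hold in $\A$.
Semialgebraic sets over $\A$ can be triangulated effectively \cite{BPR}.
\item[(A5)] The Zariski closure of a finitely generated subgroup of
$\GL(n,\Q)$ can be computed \cite{DJK}.
\end{itemize}

\subsection{Semisimple lattices}\label{Facts}

For a real Lie algebra $\fl$, let $\fl^{\nc}$ be obtained by factoring
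out the radical and then the compact simple ideals. The letter $\fg$
always denotes a real semisimple Lie algebra without compact ideals,
possibly zero. We choose its structure constants in $\A$. Let $G(\fg)$
be the identity component of $\Aut(\fg)$.

If the Zariski closure of $H\leq\Aut(\fg)$ contains $G(\fg)$, then $H$
has trivial centralizer in $\Aut(\fg)$ and no non-trivial virtually
solvable normal subgroup. By Borel's density theorem this applies to
lattices. Each lattice in $\Aut(\fg)$ has a torsion-free finite index
subgroup in $G(\fg)$ that is a direct product of irreducible lattices
\cite[Chapters V and VI]{Rag}.

A lattice $\Lambda\leq G(\fg)$ is \emph{rigid} if its projection to each
simple factor isomorphic to $\PSL(2,\R)$ is non-discrete. Equivalently,
each such projection contains an elliptic element of infinite order. A
rigid lattice is conjugate to a group of matrices over $\A$
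\cite{GR,Margulis,Rag}. The strong rigidity theorem says that an
isomorphism from a rigid lattice in $G(\fg)$ to a lattice in $G(\fg')$
is induced by a unique isomorphism $\fg\to\fg'$
\cite{Mostow,Prasad,Margulis}.

By a \emph{Fuchsian group} we mean a torsion-free lattice in
$\PSL(2,\R)$. Abstractly, this is a free group of finite rank at least
$2$, or the fundamental group of a closed orientable surface of genus at
least $2$. Roots in such a group are unique. So an automorphism that is
trivial on a finite index subgroup is trivial. A \emph{split lattice} is
a direct product
\[
\Lambda\times\Phi_1\times\cdots\times\Phi_t,\qquad t\geq 0,
\]
of a torsion-free rigid lattice $\Lambda$ and Fuchsian groups $\Phi_i$.

\begin{lemma}\label{Factors}
An isomorphism between finite index subgroups of two split lattices
matches the rigid factors, and matches the Fuchsian factors in some
order, up to commensurability. An automorphism of a split lattice
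preserves $\Lambda$ and permutes the $\Phi_i$.
\end{lemma}
\begin{proof}
Restrict the isomorphism to a direct product of irreducible lattices.
The images of these commute, and together they are Zariski dense. Hence
the identity components of their Zariski closures are complementary
normal subgroups, and each image is virtually a lattice in one of them.
The same argument for the inverse shows that these lattices are
irreducible. Strong rigidity distinguishes the Fuchsian ones from the
others. For the second claim, note that each of
$\Lambda,\Phi_1,\ldots,\Phi_t$ is the centralizer of any finite index
subgroup of the product of the remaining factors.
\end{proof}

\section{Extensions with polycyclic-by-finite kernel}\label{Extensions}

An extension $1\to R\to\Gamma\to Q\to 1$ is given by presentations of
the three groups and by the two maps. A \emph{$Q$-isomorphism} between
two extensions with quotient $Q$ is an isomorphism of the middle groups
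that induces the identity on $Q$. It need not be the identity on the
kernel. The $Q$-automorphisms of $\Gamma$ form a group $\Aut_Q(\Gamma)$.

\subsection{Nilpotent kernel}

\begin{proposition}\label{Nilpotent}
Let $1\to N_i\to\Gamma_i\to P\to 1$, $i=1,2$, be extensions where the
$N_i$ are finitely generated torsion-free nilpotent. We can decide
whether there is a $P$-isomorphism $\Gamma_1\to\Gamma_2$, and find one
if there is. We can also compute a finite generating set of
$\Aut_P(\Gamma_1)$.
\end{proposition}
\begin{proof}
By (A2) we may assume that $N_1=N_2=N\neq 1$. Let
$P=\langle x_1,\ldots,x_a\mid r_1,\ldots,r_b\rangle$, $a\geq 1$, and let
$\mathcal F$ be the free group on the $x_j$. Given an extension $\Gamma$
of $N$ with quotient $P$, choose preimages $t_j$ of the $x_j$, and put
\[
\alpha_j=\inn(t_j)|_N,\qquad n_k=r_k(t_1,\ldots,t_a)\in N.
\]
The \emph{datum} $(\alpha,n)\in\Aut(N)^a\times N^b$ is found by search.
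It determines the extension, because $\Gamma$ is presented by the
relations of $N$ together with
\begin{equation}\label{Pres}
t_jyt_j^{-1}=\alpha_j(y)\quad(y\in N),\qquad r_k(t)=n_k.
\end{equation}

Let $\mathbf N$ be the unipotent $\Q$-group with $\mathbf N(\Q)$ the
Mal'cev completion of $N$, and let $\mathbf A=\Aut(\mathbf N)$. We
define an action of $\mathbf J=\mathbf N^a\rtimes\mathbf A$ on the
affine variety $\mathbf Y=\mathbf A^a\times\mathbf N^b$. For
$\alpha\in\mathbf A^a$ and $u\in\mathbf N^a$, define
$w_k(u,\alpha)\in\mathbf N$ by the equation
\[
r_k(u_1x_1,\ldots,u_ax_a)=w_k(u,\alpha)\,r_k(x_1,\ldots,x_a)
\]
in $\mathbf N\rtimes_\alpha\mathcal F$. For $\varphi\in\mathbf A$, set
\[
u\cdot(\alpha,n)=\big(\inn(u_j)\alpha_j,\ w_k(u,\alpha)n_k\big),\qquad
\varphi\cdot(\alpha,n)=\big(\varphi\alpha_j\varphi^{-1},\ \varphi(n_k)\big).
\]
The elements $u_jx_j$ freely generate another complement to $\mathbf N$
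in $\mathbf N\rtimes_\alpha\mathcal F$, and act as
$\alpha'_j=\inn(u_j)\alpha_j$. Hence
$w_k(u'u,\alpha)=w_k(u',\alpha')w_k(u,\alpha)$. So we do have an action,
and it is given by explicit regular maps over $\Q$.

If $u\in N^a$, then $u\cdot(\alpha,n)$ is the datum of the same
extension for the preimages $u_jt_j$. Let $d_1,d_2$ be data of
$\Gamma_1,\Gamma_2$, for preimages $t_j,t_j'$. By \eqref{Pres}, there is
a $P$-isomorphism that restricts to $\varphi\in\Aut(N)$ and maps each
$t_j$ to $u_jt_j'$ if and only if $\varphi\cdot d_1=u\cdot d_2$. Thus
the $P$-isomorphisms correspond to the elements of
$J=N^a\rtimes\Aut(N)$ that map $d_1$ to $d_2$, and $\Aut_P(\Gamma_1)$
corresponds to the stabilizer of $d_1$.

It remains to put this in the form required by (A1). Take Mal'cev
coordinates $z_1,\ldots,z_h$ adapted to the isolated lower central
series of $N$, with their usual weights, so that $N$ becomes $\Z^h$. Let
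$U$ be the space of polynomials of weighted degree at most the class of
$N$. The maps $z\mapsto u\varphi(z)$ of $\mathbf N$ preserve $U$. The
integer-valued polynomials in $U$ form a lattice, which contains the
$z_i$ and has a basis of products of binomial coefficients. The map
$z\mapsto u\varphi(z)$ preserves this lattice exactly when it maps $N$
onto $N$, that is, when $u\in N$ and $\varphi\in\Aut(N)$. So $\mathbf J$
acts faithfully on $U^a$, and $J=\mathbf J(\Z)$ in this representation.
Equations for the image are obtained by elimination.

Finally, the $\mathbf J$-translates of the coordinate functions on
$\mathbf Y$ span a finite-dimensional rational $\mathbf J$-module, which
is read off from the formulas for the action. Evaluation embeds
$\mathbf Y$ equivariantly in the dual module. Apply (A1) to $\mathbf J$,
and to the algebraic stabilizer of $d_1$.
\end{proof}

\subsection{The general case}

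\begin{theorem}\label{Relative}
Let $1\to R_i\to\Gamma_i\to Q\to 1$, $i=1,2$, be extensions where the
$R_i$ are PF. We can decide whether there is a $Q$-isomorphism
$\Gamma_1\to\Gamma_2$, and find one if there is. We can also compute a
finite generating set of $\Aut_Q(\Gamma_1)$.
\end{theorem}
\begin{proof}
Let $R_i^m$ be the subgroup generated by all $m$th powers in $R_i$. It
is characteristic, of finite index, and computable. Search for $m$ such
that, for both $i$, the group $N_i=\Fitt(R_i^m)$ is torsion-free and
$A_i=R_i^m/N_i$ is free abelian. By Mal'cev's theorem, $R_i$ has a
normal finite index subgroup with these two properties. They pass to
smaller normal subgroups of finite index, so $m$ exists.

Put $P_i=\Gamma_i/N_i$. This group acts on the direct sum of the
isolated lower central factors of $N_i$, a free abelian group. Let
$\chi_i(y)\in\Z[\mathrm x]$ be the characteristic polynomial of
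$y\in P_i$. A $Q$-isomorphism $\Gamma_1\to\Gamma_2$ induces a
$Q$-isomorphism $\psi:P_1\to P_2$ such that
\begin{equation}\label{Admissible}
\psi(A_1)=A_2,\qquad \chi_2\psi=\chi_1.
\end{equation}
We will compute a finite list of isomorphisms that contains every such
$\psi$, up to conjugation by $A_2$.

We first claim that \emph{if $y\in P_i$ centralizes $A_i$, then for each
polynomial $f$ the set of $a\in A_i$ with $\chi_i(ay)=f$ is finite and
computable}. If $a\in A_i$ is unipotent, then the preimage of
$\langle a\rangle$ is a nilpotent normal subgroup of $R_i^m$; so $a=1$.
Triangularize $A_i$ over $\mathbb C$, with diagonal characters
$\lambda_j$. Then $a$ is determined by the $\lambda_j(a)$. Only finitely
many monic integer polynomials of given degree have roots of bounded
modulus. Hence $a\mapsto(\log|\lambda_j(a)|)_j$ has finite preimages of
bounded sets, and so it extends to an injective linear map on
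$A_i\otimes\R$. By numerical approximation we can therefore turn a bound
on the $|\log|\lambda_j(a)||$ into a bound on the coordinates of $a$. If
$\chi_i(ay)=f$, then each eigenvalue of $a$ is a root of $f$ divided by
an eigenvalue of $y$, because $a$ and $y$ commute. This gives the bound,
and proves the claim.

By the claim with $y=1$, each element of $A_i$ has finitely many
conjugates in $P_i$. So the centralizer $C_i$ of $A_i$ in $P_i$ has
finite index, and it can be computed. If $\psi$ satisfies
\eqref{Admissible} then $\psi(C_1)=C_2$.

The groups $P_i/A_i$ are extensions with finite kernel and quotient $Q$.
So we can list all $Q$-isomorphisms $\overline\psi:P_1/A_1\to P_2/A_2$:
there are finitely many choices for the image of each generator, and
each relator evaluates to an element of the finite kernel, which we
identify by search. Discard $\overline\psi$ unless it maps $C_1/A_1$ to
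$C_2/A_2$. Now fix $\overline\psi$. For each of finitely many generators
$c$ of $C_1$, the element $\psi(c)$ lies in a known coset of $A_2$ in
$C_2$ and has a known characteristic polynomial. The claim leaves
finitely many possibilities for the images of these generators. Fix one
of them.

Let $y_j\in P_2$ be preimages of the images under $\overline\psi$ of the
generators of $P_1$. The homomorphisms $P_1\to P_2$ that induce
$\overline\psi$, and take the prescribed values on $C_1$, map these
generators to $a_jy_j$, where $(a_j)$ runs over the solutions in $A_2$
of a computable system of linear equations. The solutions of the
homogeneous system form the group $\mathcal Z$ of derivations
$P_1/C_1\to A_2$. If $e=|P_1:C_1|$, then every derivation in
$e\mathcal Z$ is inner. So two solutions that are congruent modulo
$e\mathcal Z$ differ by conjugation by an element of $A_2$. Choose one
solution from each of the finitely many classes, and keep it if it maps
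$A_1$ bijectively to $A_2$. This completes the list.

For each $\psi$ in the list, identify $P_1$ with $P_2$ by $\psi$ and
apply Proposition~\ref{Nilpotent}. A $Q$-isomorphism exists if and only
if some $\psi$ lifts. If the two extensions are the same, then
$\Aut_Q(\Gamma_1)$ is generated by one lift of each $\psi$ that lifts,
the conjugations by $R_1$, and $\Aut_{P_1}(\Gamma_1)$.
\end{proof}

\subsection{Enumerating extensions}

A presentation such as \eqref{Pres} may collapse the intended kernel.
The criterion below for this not to happen is classical
\cite{Turing,BP}.

\begin{lemma}\label{Consistent}
Let $Y$ be a finite aspherical simplicial complex with fundamental group
$\Pi$. We can enumerate extensions $1\to K\to\Gamma\to\Pi\to 1$ with $K$
PF, in such a way that every such extension occurs up to
$\Pi$-isomorphism.
\end{lemma}
\begin{proof}
The $2$-skeleton of $Y$ gives a presentation
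$\Pi=\mathcal F/\mathcal R=\langle x_j\mid r_k\rangle$. Each $3$-simplex
gives an identity $\prod_l w_lr_{k_l}^{\epsilon_l}w_l^{-1}=1$ in
$\mathcal F$, where $\epsilon_l=\pm1$. Since $Y$ is aspherical, these
identities generate $\pi_2$ of the $2$-skeleton as a $\Pi$-module.
Enumerate the PF groups $K$, together with $\alpha_j\in\Aut(K)$ and
$n_k\in K$ that satisfy the decidable conditions
\[
r_k(\alpha)=\inn(n_k),\qquad
\textstyle\prod_l w_l(\alpha)(n_{k_l})^{\epsilon_l}=1
\]
for all relators and all of these identities. The datum of any extension
satisfies them.

Conversely, $\mathcal R$ is the quotient by $\pi_2$ of the free crossed
$\mathcal F$-module on the $r_k$. So the conditions yield an
$\mathcal F$-equivariant homomorphism $\nu:\mathcal R\to K$ with
$\nu(r_k)=n_k$ and $w(\alpha)=\inn(\nu(w))$ for $w\in\mathcal R$. The
elements $\nu(w)^{-1}w$ form a normal subgroup of
$K\rtimes_\alpha\mathcal F$ that meets $K$ trivially. The quotient has
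the presentation \eqref{Pres}, with $K$ in place of $N$.
\end{proof}

\section{Computing with semisimple lattices}\label{Semisimple}

\subsection{Certificates}

Let $X$ be the symmetric space of $G=G(\fg)$, realized as the set of
Cartan involutions of $\fg$. It is a closed semialgebraic subset of
$\mathrm{End}(\fg)$, and its metric is semialgebraic. Each $x\in X$
defines a Euclidean norm $|\cdot|_x$ on $\fg$, with operator norm
$\|\cdot\|_x$. We have $|gv|_{gx}=|v|_x$ for every isomorphism $g$ of
Lie algebras. The functions $x\mapsto\log|v|_x$ are Lipschitz, uniformly
in $v\neq 0$. Given a base point $o$ with coordinates in $\A$, put
\[
B(r)=\{x\in X\mid r^{-1}|v|_o\leq|v|_x\leq r|v|_o
\text{ for all }v\in\fg\}.
\]
These compact sets exhaust $X$. If $\gamma\in\Aut(\fg)$, then
$\gamma o\in B(r)$ if and only if $\|\gamma\|_o\leq r$.

A \emph{certificate} for $\Lambda\leq G$ consists of the following data,
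all defined over $\A$.
\begin{itemize}
\item[(C1)] A finite generating set $F$ of $\Lambda$ with $1\in F$, and
a connected open semialgebraic set $\Omega\subseteq X$, such that
$f\Omega\cap\Omega\neq\emptyset$ for all $f\in F$.
\item[(C2)] A continuous open semialgebraic map $\pi$ from $\Omega$ onto
a closed subset $M$ of some $\R^d$. For $x,y\in\Omega$ there is at most
one $f\in F$ with $y=fx$, and there is one if and only if
$\pi(x)=\pi(y)$.
\item[(C3)] A number $c>0$, and a finite set $V$ of non-zero nilpotent
elements of $\fg$, with a word over $F\cup F^{-1}$ for each
$\exp(\ad v)$, $v\in V$. The function
$h(x)=\min(\{c\}\cup\{|v|_x\mid v\in V\})$ on $\Omega$ factors through
$\pi$, and $1/h$ is proper on $M$.
\item[(C4)] Finitely many semialgebraic $C^1$ maps, from bounded open
subsets of $\R^{\dim X}$ to $X$, that have bounded Jacobians and whose
images cover $\Omega$.
\end{itemize}
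All of the conditions are first-order. By (A4) we can enumerate the
certificates, for all $\fg$.

\begin{proposition}\label{Sound}
If $\Lambda$ has a certificate, then it is a torsion-free lattice in
$G$, and $\pi$ identifies $\Lambda\backslash X$ with $M$. From the
certificate we can compute
\begin{itemize}
\item[{\rm (i)}] a finite presentation of $\Lambda$ on $F$, and a finite
aspherical complex with fundamental group $\Lambda$;
\item[{\rm (ii)}] the finite set of $\gamma\in\Lambda$ with
$\|\gamma\|_o\leq r$, for any rational $r$.
\end{itemize}
In particular, membership in $\Lambda$ of matrices over $\A$ is
decidable.
\end{proposition}
\begin{proof}
By (C2), no $f\neq 1$ in $F$ fixes a point of $\Omega$. Since $F$ is
finite, $\pi$ is locally injective, hence a local homeomorphism. Any two
local sections differ locally by an element of $F$. So $M$ is a
connected Riemannian manifold for which $\pi$ is a local isometry. The
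function $\log h$ on $M$ is Lipschitz and proper. Therefore bounded
subsets of $M$ are relatively compact, and $M$ is complete.

It follows that there is a Riemannian covering $p:X\to M$ that agrees
with $\pi$ near some point. As $\Omega$ is connected, $p=\pi$ on
$\Omega$. Let $\Lambda'$ be the deck group. It acts freely, and
$\Lambda'\Omega=X$. If $f\in F$, then $pf=p$ on a non-empty open set, so
$f\in\Lambda'$. If $\gamma\in\Lambda'$ and $x,\gamma x\in\Omega$, then
$\gamma x=fx$ for some $f\in F$, so $\gamma=f$. Thus
\begin{equation}\label{Neighbors}
F=\{\gamma\in\Lambda'\mid\gamma\Omega\cap\Omega\neq\emptyset\}.
\end{equation}
By Macbeath's theorem \cite{Macbeath}, $F$ generates $\Lambda'$, with
defining relations $f\cdot f'=(ff')$ for those $f,f'$ such that
$\Omega\cap f\Omega\cap ff'\Omega\neq\emptyset$. Hence
$\Lambda'=\Lambda$. This group is torsion-free because it acts freely on
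$X$, and it has finite covolume by (C4).

A triangulation presents $M$ as a union of open simplices of a finite
complex. Such a union deformation retracts onto a subcomplex of the
barycentric subdivision. We identify the fundamental group of this
subcomplex with $\Lambda$ by search. This proves (i).

For (ii), search for finite sets $F',F''\subseteq\Lambda$ such that
$B(r)\subseteq F'\Omega$ and $o\in F''\Omega$. If $\gamma o\in B(r)$,
then $\gamma\in F'F(F'')^{-1}$ by \eqref{Neighbors}.
\end{proof}

The existence of certificates comes from reduction theory; compare the
semialgebraic structure on arithmetic quotients in \cite{BKT}.

\begin{proposition}\label{Complete}
Let $\Lambda\leq G$ be a torsion-free lattice with entries in $\A$ that
is a direct product of irreducible lattices. Then $\Lambda$ has a
certificate.
\end{proposition}
\begin{proof}
We first find a connected open semialgebraic set $\Omega$, a constant
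$c>0$, and a $\Lambda$-invariant set $\mathcal V$ of non-zero nilpotent
elements with $\exp(\ad\mathcal V)\subseteq\Lambda$, such that
\begin{itemize}
\item[(a)] $\Lambda\Omega=X$, the set
$F=\{\gamma\in\Lambda\mid\gamma\Omega\cap\Omega\neq\emptyset\}$ is
finite, and (C4) holds;
\item[(b)] for $h(x)=\inf(\{c\}\cup\{|v|_x\mid v\in\mathcal V\})$, the
function $1/h$ is proper on $\Lambda\backslash X$;
\item[(c)] on $\Omega$, the function $h$ is unchanged if $\mathcal V$ is
replaced by a suitable finite subset $V$.
\end{itemize}
We may take products of the sets $\Omega$, unions of the sets
$\mathcal V$, and the least $c$. So assume that $\Lambda$ is
irreducible. If it is cocompact, take $\Omega$ to be the interior of a
large $B(r)$, and $\mathcal V=\emptyset$.

Otherwise, either $G$ has rank one, or $\Lambda$ is arithmetic for a
$\Q$-form $\fg_\Q$ of $\fg$ \cite[Chapter~IX]{Margulis}. In both cases
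there is a finite union of open Siegel sets that satisfies the first two
parts of (a); see \cite{GR} and \cite[\S\S13, 15]{Borel}. We adjoin the
interior of a large $B(r)$ to make the union connected. In horospherical
coordinates, a Siegel set consists of points $naz$. Here $n$ and $z$
range over bounded sets, which we choose to be semialgebraic, and $a$
ranges over the elements of a split torus on which the simple roots
$\alpha_j$ exceed a constant. In the bounded coordinates
$s_j=\alpha_j(a)^{-1}$, the volume form is a bounded multiple of
$\prod_js_j^{k_j-1}\,ds\,dn\,dz$, where $\sum_jk_j\alpha_j$ is the sum
of the positive roots with multiplicities. Since $k_j\geq1$, we get
(C4).

Suppose that $G$ has rank one. There are finitely many cusps, and
$\Lambda$ meets the unipotent radical at each cusp in a lattice
\cite{GR}. For each cusp choose $v\neq0$ in the center of the Lie
algebra of that radical, with $\exp(\ad v)\in\Lambda$. Let $\mathcal V$
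be the union of the $\Lambda$-orbits of these vectors. The sets
$\{x\mid|v|_x<c\}$ for $v\in\mathcal V$ are horoballs. Each arises from
finitely many $v$, since a cusp stabilizer acts isometrically on the
center and preserves a lattice there. For small $c$, distinct horoballs
are disjoint, only finitely many of them meet $\Omega$, and their
complement is compact modulo $\Lambda$. This gives (b) and (c).

Now suppose that $\Lambda$ is arithmetic. Choose a $\Lambda$-invariant
lattice $\fg_\Z$ in $\fg_\Q$. After multiplying it by a suitable
integer, $\ad v$ is integral for all $v\in\fg_\Z$, and
$\exp(\ad v)\in\Lambda$ for all nilpotent $v\in\fg_\Z$. Let $\mathcal V$
be the set of non-zero nilpotent elements of $\fg_\Z$. If $c$ is small,
then $v\in\fg_\Z$ and $|v|_x<c$ force the integral characteristic
polynomial of $\ad v$ to be a power of the indeterminate. So $h(x)$ is
the minimum of $c$ and the length of a shortest non-zero vector of
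$\fg_\Z$. Mahler's criterion \cite[\S8]{Borel} gives (b). On a Siegel
set the elements $a^{-1}na$ are bounded. Hence $|v|_x$ is uniformly
comparable to $\max_j|v_j|\,|a^{-1}e_j|_o$, where $v=\sum_jv_je_j$ in a
basis of $\fg_\Q$ that diagonalizes the torus. A shortest vector has
length at most a constant times $\min_j|a^{-1}e_j|_o$. So its
coordinates are bounded, and (c) follows.

It remains to construct $\pi$. Let $\phi\geq0$ be a continuous
semialgebraic function on $X$ that is positive exactly on $\Omega$. For
each monomial $\mu$ of degree less than $2|F|$ in the coordinates of
$\mathrm{End}(\fg)$, set
\[
\pi_\mu(x)=\sum_{\gamma\in\Lambda}\phi(\gamma x)\mu(\gamma x).
\]
This function is $\Lambda$-invariant. On $\Omega$ only the terms with
$\gamma\in F$ contribute, so it is continuous and semialgebraic there.
The $\pi_\mu(x)$ are moments of a non-zero measure with at most $|F|$
atoms, all in $\Lambda x$. By polynomial interpolation they determine
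this measure, and hence the orbit $\Lambda x$. So $((\pi_\mu)_\mu,1/h)$
is a continuous, injective, proper map $\Lambda\backslash X\to\R^d$. It
is therefore a homeomorphism onto a closed set $M$. Let $\pi$ be the
induced map on $\Omega$. Since $\Lambda$ acts freely on $X$, (C1)--(C4)
hold.

The elements of $F$ are defined over $\A$, and so are those of $V$,
being logarithms of unipotent elements of $\Lambda$. By (A4), the
remaining coefficients can be chosen in $\A$.
\end{proof}

\subsection{Isomorphisms of lattices}

\begin{corollary}\label{Generators}
Let $H$ be a lattice in $\Aut(\fg)$, given by finitely many generators
with entries in $\A$. We can compute a certificate for a finite index
subgroup of $H$, a finite presentation of $H$, and the elements of $H$
of bounded norm. Membership in $H$ is decidable.
\end{corollary}
\begin{proof}
Search for a certificate with $F\subseteq H$; one exists by
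Proposition~\ref{Complete}. The certified group has finite index in $H$.
Now use Lemma~\ref{Schreier} and Proposition~\ref{Sound}.
\end{proof}

\begin{theorem}\label{Conjugators}
Let $H_i\leq\Aut(\fg_i)$, $i=1,2$, be lattices as in
Corollary~{\rm\ref{Generators}}. The isomorphisms $g:\fg_1\to\fg_2$ such
that $gH_1g^{-1}=H_2$ fall into finitely many cosets $H_2g$, and we can
compute a representative over $\A$ of each coset.
\end{theorem}
\begin{proof}
Let $o_i$ be the base points. If $|v|_{o_1}\leq 1$, then
$\|\exp(\ad v)\|_{o_1}$ has a computable bound. By listing the unipotent
elements of $H_1$ within this bound, we find a rational $\varepsilon>0$
such that $|v|_{o_1}\geq\varepsilon$ for all non-zero nilpotent $v$ with
$\exp(\ad v)\in H_1$.

Take a certificate for some $\Lambda\fis H_2$, with notation as in
(C1)--(C3). The subset of $M$ where $h\geq\min(c,\varepsilon)$ is
compact. Search for $r$ such that it lies in $\pi(\Omega\cap B(r))$.

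Suppose that $gH_1g^{-1}=H_2$. After multiplying $g$ on the left by an
element of $\Lambda$, we have $x=go_1\in\Omega$. For $v\in V$, the
element $g^{-1}v$ is nilpotent and $\exp(\ad g^{-1}v)\in H_1$. So
$|v|_x=|g^{-1}v|_{o_1}\geq\varepsilon$, and
$h(x)\geq\min(c,\varepsilon)$. After a second such multiplication, we
may assume that $x\in B(r)$. Then for each generator $s$ of $H_1$,
\[
\|gsg^{-1}\|_{o_2}\leq r^2\|gsg^{-1}\|_x=r^2\|s\|_{o_1}.
\]
This leaves a computable finite set of possibilities for the tuple
$(gsg^{-1})_s$. Each tuple is realized by at most one isomorphism $g$,
because $H_1$ has trivial centralizer. By (A4) we can decide whether $g$
exists and compute it. Finally, $gH_1g^{-1}=H_2$ is checked by
membership testing.
\end{proof}

\section{The structure of groups in $\mathcal L$}\label{Structure}

\subsection{Lattices in connected Lie groups}

Suppose that $\Gamma$ has a PF normal subgroup $K$ such that $\Gamma/K$
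is virtually a split lattice. Let $\fv$ be the real Lie algebra of the
Mal'cev completion of $\Fitt(K)$ modulo torsion. Then $\Gamma$ acts on
$\fv$. Let $\fl$ be the real Lie algebra of the Zariski closure of its
image in $\GL(\fv)$. We put $\fs(\Gamma)=\fl^{\nc}$, and denote the
adjoint action by
\[
\theta:\Gamma\to\Aut(\fs(\Gamma)).
\]
Any two choices of $K$ are commensurable. So $\fv$, $\fs(\Gamma)$, and
$\theta$ are preserved by isomorphisms. They are also unaffected by
passage to a finite index subgroup, or to the quotient by a finite
normal subgroup. The Zariski closure of $\theta(\Gamma)$ contains
$G(\fs(\Gamma))$; in particular $\theta(K)=1$.

Let $L$ be a connected Lie group. Factoring out its largest compact
connected normal subgroup changes a lattice only by a finite kernel. So
in studying $\mathcal L$ we may assume that this subgroup is trivial.
Then the nilradical $N$ is simply connected, and no compact simple
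factor of a Levi subgroup centralizes the radical. Under this last
hypothesis each lattice of $L$ meets $N$ in a lattice, and also meets
the product of the radical and the compact Levi factors in a lattice;
see \cite[Theorem~1.3]{Geng} for these results of Mostow and Wang.

Let $\fn$ be the Lie algebra of $N$. Put $\fg_L=\mathrm{Lie}(L)^{\nc}$,
and let $p:L\to G(\fg_L)$ be the natural map. We regard $\fg_L$ as an
ideal of a Levi subalgebra.

\begin{lemma}\label{Lie}
Let $\Delta$ be a lattice in $L$, with $L$ as above.
\begin{itemize}
\item[{\rm (i)}] $p(\Delta)$ is a lattice, and $K=\Delta\cap\ker p$ is
PF.
\item[{\rm (ii)}] $\fs(\Delta)$ is $\Delta$-equivariantly isomorphic to
the sum $\fg_*$ of the simple ideals of $\fg_L$ that act non-trivially
on $\fn$.
\item[{\rm (iii)}] Let $\mathfrak a$ be a simple ideal of $\fg_L$ that
acts trivially on $\fn$. Suppose that $\Delta\to G(\mathfrak a)$ has
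discrete image, and let $\Delta'$ be its kernel. Then
$\Delta'C_\Delta(\Delta')\fis\Delta$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Modulo the radical and the compact Levi factors, $\Delta$ becomes a
lattice in a semisimple group without compact factors. Its image
$p(\Delta)$ in the adjoint group is a lattice
\cite[Corollary~5.17]{Rag}. The group $L/N$ has reductive Lie algebra.
The kernel of $p$ on $L/N$ is $ZC$, where $Z$ is the center, which is
compactly generated, and $C$ is a compact normal subgroup. The image of
$\Delta$ in $L/N$ is discrete, so it meets $C$ in a finite group. Modulo
this finite group, $K/(\Delta\cap N)$ is a discrete subgroup of $ZC/C$.
It is thus finitely generated, and centralized by $\Delta$. Hence $K$ is
PF.

(ii) Since $\Delta\cap N\leq\Fitt(K)$, we have $\fn\subseteq\fv$. By the
proof of (i), $\Delta$ acts trivially on $\fv/\fn$. So restriction to
$\fn$ has unipotent kernel on the Zariski closure of $\Delta$, and we
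may compute $\fs(\Delta)$ from the action on $\fn$. Let $\mathfrak m$ be
the Lie algebra of the Zariski closure of the image of $L$ in
$\GL(\fn)$. It has the same derived algebra as the image of
$\mathrm{Lie}(L)$. Thus $\mathfrak m^{\nc}=\fg_*$. By Borel density, the
Lie algebra of the Zariski closure of $\Delta$ maps onto $\fg_*$. The
kernel is an extension of a solvable algebra by a compact one. This
proves (ii).

(iii) A Levi subalgebra acts trivially on the radical modulo $\fn$. By
complete reducibility, $\mathfrak a$ centralizes the radical, and so is
an ideal of $\mathrm{Lie}(L)$. Let $S$ be the corresponding connected
subgroup, and let $L'$ be the kernel of $L\to G(\mathfrak a)$. Then $L'$
centralizes $S$, and $L=SL'$. Since $\Delta L'$ is closed, $\Delta'$ is
a lattice in $L'$, and therefore in its normalizer
$\mathcal N=N_{L'}(\Delta')$ \cite[Lemma~1.6]{Rag}. The group
$\mathcal N/\Delta'$ has finite Haar measure, so it is compact. The
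identity component of $\mathcal N$ centralizes the discrete group
$\Delta'$. Hence $\mathcal N$ has finite image in $\Out(\Delta')$. An
element $sl'\in\Delta$, with $s\in S$ and $l'\in L'$, acts on $\Delta'$
as $l'\in\mathcal N$ does. So $\Delta$ also has finite image in
$\Out(\Delta')$.
\end{proof}

\subsection{Computing the structure}

A \emph{frame} for $\Gamma$ consists of a normal subgroup
$\Gamma'\fis\Gamma$ and an extension
\[
1\to K\to\Gamma'\to\Lambda\times\Phi_1\times\cdots\times\Phi_t\to 1,
\]
where $K$ is PF, the quotient is a split lattice, and its rigid factor
$\Lambda\leq G(\fg)$ comes with a certificate. Then $K$ is the largest
PF normal subgroup of $\Gamma'$, so it is normal in $\Gamma$.

\begin{proposition}\label{Frame}
Each $\Gamma\in\mathcal L$ has a frame, and we can compute one from a
finite presentation of $\Gamma$.
\end{proposition}
\begin{proof}
By Lemma~\ref{Lie}~(i), some normal finite index subgroup of $\Gamma$ is
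an extension of a PF group $K$ by a semisimple lattice. In that lattice
choose a torsion-free product of irreducible lattices of finite index.
Intersect the factors with the core of this product in $\Gamma/K$. By
the proof of Lemma~\ref{Factors}, $\Gamma$ permutes these intersections,
so their product is normal. The rigid factor can be conjugated to have
entries in $\A$, and then Proposition~\ref{Complete} applies. Thus a
frame exists.

We can enumerate the certified rigid lattices, since rigidity is
witnessed by finitely many elliptic elements of infinite order. We can
also enumerate the Fuchsian groups as abstract groups. For each
resulting split lattice we have a finite aspherical complex, by
Proposition~\ref{Sound}. Lemma~\ref{Consistent} enumerates the
extensions of PF groups by these split lattices. Search for an
isomorphism between one of the extensions and a normal finite index
subgroup of $\Gamma$.
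\end{proof}

Fix $\Gamma\in\mathcal L$ and a frame. We call $\Phi_i$ \emph{inert} if
$\theta(\Phi_i)=1$, and \emph{active} otherwise. Let $D_i$ be the kernel
of $\Gamma'\to\Phi_i$.

\begin{lemma}\label{Dichotomy}\
\begin{itemize}
\item[{\rm (i)}] If $\Phi_i$ is active, then it acts non-trivially on
just one simple ideal $\fs_i$ of $\fs(\Gamma)$. This ideal is isomorphic
to $\mathfrak{sl}(2,\R)$, and $\Phi_i$ embeds as a lattice in
$\Aut(\fs_i)$. The other factors of $\Gamma'/K$ act trivially on
$\fs_i$.
\item[{\rm (ii)}] If $\Phi_i$ is inert, then there is $D_i^*\fis D_i$
such that $C_{\Gamma'}(D_i^*)$ maps onto a finite index subgroup of
$\Phi_i$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Delta\leq L$ be a lattice as in Lemma~\ref{Lie} that is the
quotient of some $\Gamma^*\fis\Gamma$ by a finite normal subgroup. By
Lemma~\ref{Factors}, $\Phi_i$ is virtually a lattice in $G(\mathfrak a)$
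for an ideal $\mathfrak a\cong\mathfrak{sl}(2,\R)$ of $\fg_L$. The other
factors virtually form a lattice for the complementary ideal.

Suppose that $\mathfrak a\subseteq\fg_*$. By Lemma~\ref{Lie}~(ii), the
assertions of (i) hold for finite index subgroups of the factors. They
then hold for the factors themselves: $\Phi_i$ is torsion-free, distinct
factors commute, and an automorphism that centralizes a Zariski dense
subgroup of $G(\mathfrak b)$, for an ideal $\mathfrak b$, is trivial on
$\mathfrak b$.

Suppose that $\mathfrak a\not\subseteq\fg_*$. Then $\theta(\Phi_i)$ is a
finite normal subgroup of $\theta(\Gamma')$, so it is trivial. By
Lemma~\ref{Lie}~(iii), finitely many elements of $C_\Delta(\Delta')$
generate a finite index subgroup of $\Delta/\Delta'$. Lift them to
$\Gamma^*$. The preimage of $\Delta'$ in $\Gamma^*$ is commensurable
with $D_i$, and each lift has only finitely many conjugates under this
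preimage. So the lifts centralize a finite index subgroup of $D_i$.
\end{proof}

By Lemma~\ref{Factors} and strong rigidity, the action of $\Gamma$ on
$\Lambda$ defines an action on $\fg$. Through $\theta$, the group
$\Gamma$ also acts on the sum of the ideals $\fs_i$. It acts on the
product of the inert factors by conjugation. We thus have homomorphisms
\[
\rho:\Gamma\to\Aut(\fr),\quad
\fr=\fg\oplus\bigoplus_{\Phi_i\text{ active}}\fs_i,
\qquad\text{and}\qquad
\sigma:\Gamma\to\Aut\Big(\prod_{\Phi_i\text{ inert}}\Phi_i\Big).
\]
Put $H=\rho(\Gamma)$ and $E=\sigma(\Gamma)$. Let $Q\leq H\times E$ be
the image of $(\rho,\sigma)$, and let $R$ be its kernel.

\begin{proposition}\label{Canonical}\
\begin{itemize}
\item[{\rm (i)}] $H$ is a lattice in $\Aut(\fr)$, $Q\fis H\times E$, and
$R$ is the largest PF normal subgroup of $\Gamma$.
\item[{\rm (ii)}] We can compute $\rho$ over $\A$, the map $\sigma$, and
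presentations of $H$, $E$, $Q$, and $R$.
\item[{\rm (iii)}] Let $f:\Gamma_1\to\Gamma_2$ be an isomorphism of
groups in $\mathcal L$, each with a frame. Then there are isomorphisms
$g:\fr_1\to\fr_2$ and $\beta:E_1\to E_2$ such that
\[
\rho_2(f(\gamma))=g\rho_1(\gamma)g^{-1},\qquad
\sigma_2(f(\gamma))=\beta(\sigma_1(\gamma))\qquad(\gamma\in\Gamma_1).
\]
\end{itemize}
\end{proposition}
\begin{proof}
(i) By Lemma~\ref{Dichotomy}, $(\rho,\sigma)$ embeds $\Gamma'/K$ as the
direct product of a lattice in $\Aut(\fr)$ and the inert factors. So
$K\fis R$. Neither $H$ nor $E$ has a non-trivial PF normal subgroup.

(ii) The matrix of a generator of $\Gamma$ on $\fg$ is the unique
solution of its conjugation equations on the generators of $\Lambda$.
The action on $\fv$ is computed by (A2). We get $\theta$ from (A5) and
linear algebra over $\A$, and so we know which factors are active.
Corollary~\ref{Generators} gives a presentation of $H$. By (A3) we can
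decide which coset representatives of $\Gamma'$ induce inner
automorphisms of the product of the inert factors. This gives a
presentation of $E$. Coset enumeration in $H\times E$ now yields $Q$,
and tells us which cosets of $\Gamma'$ meet $R$. So we obtain $R$ as a
finite extension of $K$.

(iii) The map $f$ induces an isomorphism between finite index subgroups
of the two split lattices. By Lemma~\ref{Factors} and strong rigidity,
it induces an isomorphism $\fg_1\to\fg_2$ that is equivariant for a
normal finite index subgroup of $\Gamma_1$. Since lattices have trivial
centralizer, this isomorphism is equivariant for $\Gamma_1$. Also $f$
induces an equivariant isomorphism $\fs(\Gamma_1)\to\fs(\Gamma_2)$. So
it matches active factors with active factors, and we obtain $g$.
Finally, $\ker\sigma$ consists of the elements that centralize, modulo
$R$, a finite index subgroup of the product of the inert factors. Hence
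$f(\ker\sigma_1)=\ker\sigma_2$.
\end{proof}

In the situation of (iii), we say that $f$ \emph{induces} $(g,\beta)$.

\subsection{The inert factors}

The product of the inert factors is a normal finite index subgroup of
$E$, and has trivial centralizer there.

\begin{proposition}\label{Wreath}
Given two such groups $E_1,E_2$, we can decide whether they are
isomorphic, find an isomorphism if there is one, and compute a finite
generating set of $\Aut(E_1)$.
\end{proposition}
\begin{proof}
The group $E$ permutes its Fuchsian factors. For each orbit
$\mathcal O$, choose $\Phi\in\mathcal O$ and put
$S_{\mathcal O}=N_E(\Phi)/C_E(\Phi)$. This is a finite extension of
$\Phi$, hence hyperbolic, and we compute a presentation as in
Proposition~\ref{Canonical}~(ii). A transversal for $N_E(\Phi)$ in $E$
defines the usual homomorphism
$E\to S_{\mathcal O}\wr\Sym(|\mathcal O|)$. Together these maps embed
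$E$ in
\[
W=\prod_{\mathcal O}S_{\mathcal O}\wr\Sym(|\mathcal O|).
\]
The image contains the product of the Fuchsian factors, so it has finite
index.

Consider the isomorphisms $W_1\to W_2$ that are given by a
size-preserving bijection between the orbits, and isomorphisms between
the corresponding groups $S_{\mathcal O}$, applied in every coordinate.
Call the composite of such a map with an inner automorphism
\emph{standard}.

Both $N_E(\Phi)$ and $C_E(\Phi)$ depend only on the commensurability
class of $\Phi$. By Lemma~\ref{Factors}, an isomorphism $E_1\to E_2$
carries the choices made for $E_1$ to an admissible set of choices for
$E_2$. Changing the transversals changes the embedding by an inner
automorphism of $W_2$. Changing $\Phi$ within its orbit changes it
further by an isomorphism between the groups $S_{\mathcal O}$.
Therefore every isomorphism $E_1\to E_2$ is the restriction of a
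standard one.

By (A3), we can decide whether a standard isomorphism
$\omega:W_1\to W_2$ exists and find one. We can also compute generators
for the group $\mathcal D$ of standard automorphisms of $W_1$. Since
$W_1$ has finitely many subgroups of each finite index, the
$\mathcal D$-orbit of $E_1$ is finite and computable. Now $E_1\cong E_2$
if and only if this orbit contains $\omega^{-1}(E_2)$. The Schreier
generators of the stabilizer of $E_1$ restrict to generators of
$\Aut(E_1)$.
\end{proof}

The next result has no analog for arbitrary extensions. It is the reason
that the infinite group $\Out(E)$ causes no undecidability in
$\mathcal L$.

\begin{proposition}\label{Lifting}
Let $B_0$ be the group of $\beta\in\Aut(E)$ such that $(1,\beta)$ is
induced by an automorphism of $\Gamma$. Then $B_0\fis\Aut(E)$.
\end{proposition}
\begin{proof}
Put $D=\ker\sigma$. Then $\rho(D)$ is normal of finite index in $H$, and
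so has trivial centralizer. Hence an automorphism of $\Gamma$ that is
the identity on $D$ induces a pair of the form $(1,\beta)$. We show that
a finite index subgroup of $\Aut(E)$ arises in this way. Below, $i$ and
$j$ index inert factors.

We first prove that the coupling $\kappa:E\to\Out(D)$ has finite image.
Let $C_i=C_{\Gamma'}(D_i^*)$, with $D_i^*$ as in
Lemma~\ref{Dichotomy}~(ii). This group has trivial image in every factor
of $\Gamma'/K$ except $\Phi_i$. So $\sigma(C_i)\fis\Phi_i$. The finitely
generated group $D$ has a characteristic finite index subgroup $D^*$
contained in all $D_i^*$. The center $Z(D^*)$ is an abelian normal
subgroup of $\Gamma$; so it lies in $R$ and is finitely generated. The
automorphisms of $D$ that are trivial on $D^*$ and on $D/D^*$ have
finite image in $\Out(D)$, because $H^1(D/D^*,Z(D^*))$ is finite. Thus
each $\kappa(\Phi_i)$ is finite, and so is $\kappa(E)$.

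Let $Z=Z(D)$, which is finitely generated for the same reason. The set
$\mathcal T$ of equivalence classes of extensions with kernel $D$,
quotient $E$, and coupling $\kappa$ is a torsor under $H^2(E,Z)$
\cite[IV.6]{Brown}. The group $B_1=\{\beta\mid\kappa\beta=\kappa\}$ has
finite index in $\Aut(E)$, since $E$ has only finitely many
homomorphisms to $\kappa(E)$. It acts on $\mathcal T$ by pullback. The
stabilizer of $[\Gamma]$ consists of the $\beta$ induced by
automorphisms that are the identity on $D$. So it suffices to show that
the orbit of $[\Gamma]$ is finite.

Choose a characteristic finite index subgroup of $E$ inside
$\ker\kappa\cap\prod_i\Phi_i$, and let $\Phi_i'$ be its intersection
with $\Phi_i$. By Lemma~\ref{Factors}, $E'=\prod_i\Phi_i'$ is
characteristic in $E$. For any extension in $\mathcal T$, the
centralizer of $D$ in the preimage of $E'$ is a central extension with
kernel $Z$ and quotient $E'$. Taking its rational class defines a
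$B_1$-equivariant map
\[
\xi:\mathcal T\to H^2(E',Z\otimes\Q),
\]
where $B_1$ acts trivially on the coefficients. The map $\xi$ is affine
over the natural homomorphism $H^2(E,Z)\to H^2(E',Z\otimes\Q)$. The
kernel of this homomorphism is torsion, by transfer. It is finite,
because $E$ is finitely presented and so $H^2(E,Z)$ is finitely
generated. Hence $\xi$ has finite fibers.

For $i\neq j$, the K\"unneth component of $\xi([\Gamma])$ in
$H^1(\Phi_i',\Q)\otimes H^1(\Phi_j',\Q)\otimes Z$ is the commutator
pairing. It maps $a\in\Phi_i'$, $b\in\Phi_j'$ to
$[\tilde a,\tilde b]\otimes 1$, where $\tilde a,\tilde b$ are preimages
in $C_\Gamma(D)$. The pairing is bilinear, so to prove that it vanishes
we may replace $\tilde a$ and $\tilde b$ by powers. Then $\tilde a=cd$
with $c\in C_i$ and $d\in D$, while $\tilde b\in D_i^*$. Now $\tilde b$
commutes with both $c$ and $d$. So this component is zero, and
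\[
\xi([\Gamma])\in\bigoplus_iH^2(\Phi_i',\Z)\otimes Z\otimes\Q.
\]
Each $H^2(\Phi_i',\Z)$ is $0$ or $\Z$, and $B_1$ permutes the generators
of these groups up to sign. Hence $\xi([\Gamma])$ has finite orbit, and
so does $[\Gamma]$.
\end{proof}

\section{Solution of the isomorphism problem}\label{Algorithm}

\subsection{The algorithm}

Let $\Gamma_1,\Gamma_2\in\mathcal L$, with frames. We use subscripts to
distinguish the objects of Proposition~\ref{Canonical}.

\vspace*{10pt}

${\tt Lift}(\Gamma_1,\Gamma_2,g,\beta)$

\vspace*{1mm}

Input: isomorphisms $g:\fr_1\to\fr_2$ over $\A$ and $\beta:E_1\to E_2$,
with $gH_1g^{-1}=H_2$.

Output: an isomorphism $\Gamma_1\to\Gamma_2$ that induces $(g,\beta)$,
or ${\tt false}$ if there is none.

\begin{enumerate}
\item If $(g,\beta)$ does not map $Q_1$ onto $Q_2$ then return
${\tt false}$.
\item Identify $Q_1$ with $Q_2$ by $(g,\beta)$, and return the result of
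Theorem~\ref{Relative} for the extensions
$1\to R_i\to\Gamma_i\to Q_2\to 1$.
\end{enumerate}

\vspace*{10pt}

Step (1) compares two finite index subgroups of $H_2\times E_2$. Note
that ${\tt Lift}(\Gamma_1,\Gamma_1,1,\beta)$ tests membership of $\beta$
in the group $B_0$ of Proposition~\ref{Lifting}.

\vspace*{10pt}

${\tt Isomorphism}(\Gamma_1,\Gamma_2)$

\vspace*{1mm}

Input: finite presentations of $\Gamma_1,\Gamma_2\in\mathcal L$.

Output: an isomorphism $\Gamma_1\to\Gamma_2$, or ${\tt false}$ if there
is none.

\begin{enumerate}
\item For $i=1,2$, compute a frame for $\Gamma_i$, and then $\rho_i$,
$\sigma_i$, $H_i$, $E_i$, $Q_i$, $R_i$.
\item Compute representatives $g_1,\ldots,g_k$ for $H_1,H_2$ by
Theorem~\ref{Conjugators}.
\item If $E_1\not\cong E_2$ then return ${\tt false}$,

else find an isomorphism $\beta_0:E_1\to E_2$ and generators of
$\Aut(E_1)$.
\item Compute a left transversal $\beta_1,\ldots,\beta_l$ for $B_0$ in
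$\Aut(E_1)$.
\item If some ${\tt Lift}(\Gamma_1,\Gamma_2,g_j,\beta_0\beta_m)$, for
$1\leq j\leq k$ and $1\leq m\leq l$, is an isomorphism then return it,

else return ${\tt false}$.
\end{enumerate}

\vspace*{5pt}

\begin{proof}[Proof of the Main Theorem]
Step (1) is effective by Propositions~\ref{Frame} and \ref{Canonical},
and step (3) by Proposition~\ref{Wreath}. Step (4) terminates by
Proposition~\ref{Lifting} and Lemma~\ref{Schreier}. Any map that is
returned is an isomorphism.

Conversely, let $f:\Gamma_1\to\Gamma_2$ be an isomorphism. It induces a
pair $(g,\beta)$, by Proposition~\ref{Canonical}~(iii). After composing
$f$ with an inner automorphism of $\Gamma_2$, we have $g=g_j$ for some
$j$. Write $\beta=\beta_0\beta_m\beta'$ with $\beta'\in B_0$, and let
$f'\in\Aut(\Gamma_1)$ induce $(1,\beta')$. Then $f\circ(f')^{-1}$
induces $(g_j,\beta_0\beta_m)$. So step (5) returns an isomorphism.

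Finally, take $\Gamma_2=\Gamma_1$ with the same frame, and $\beta_0=1$.
The argument just given shows that $\Aut(\Gamma_1)$ is generated by the
inner automorphisms, the lifts found in step (5), lifts of the Schreier
generators of $B_0$, and $\Aut_{Q_1}(\Gamma_1)$. Theorem~\ref{Relative}
supplies generators of the last group.
\end{proof}

\subsection{Arithmetic groups given by matrices}

\begin{corollary}\label{Matrices}
Isomorphism of arithmetic groups is decidable. The groups may be given
by finite presentations, by finite generating sets of rational matrices,
or explicitly in the sense of {\rm\cite{GSI}}.
\end{corollary}
\begin{proof}
An explicitly given group has a computable finite generating set
\cite{GSI}. So it suffices to compute a presentation of an arithmetic
group $\Gamma\leq\GL(n,\Q)$ from generators. The sum of the translates
of $\Z^n$ under $\Gamma$ is a lattice, which we reach after finitely
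many applications of the generators and their inverses. Hence we may
assume that $\Gamma\leq\GL(n,\Z)$; cf.~\cite[Section~5]{DFH}.

Compute the real Lie algebra $\fl$ of the Zariski closure of $\Gamma$.
The image $H$ of $\Gamma$ in $\Aut(\fl^{\nc})$ is a lattice, since
$\Gamma$ is arithmetic. The kernel $K$ is a discrete subgroup of an
amenable Lie group. So it is virtually solvable by the Tits alternative,
and PF because it consists of integer matrices.
Corollary~\ref{Generators} gives a presentation of $H$ on the images of
the generators of $\Gamma$. The relators evaluate to normal generators
of $K$. Adjoin conjugates of these until the subgroup that they generate
is normal; this process terminates, and is effective by (A2). Again by
(A2), we get a presentation of $K$, and then one of $\Gamma$.
\end{proof}

\subsection{Locally homogeneous manifolds}

Consider the closed manifolds $\Gamma\backslash L/K$, where $L$ is a Lie
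group with finitely many components, $K$ is a maximal compact subgroup,
and $\Gamma$ is a torsion-free cocompact lattice.

\begin{corollary}
Given two finite simplicial complexes that are homeomorphic to such
manifolds, we can decide whether they are homotopy equivalent. In
dimensions at least $5$, we can decide whether they are homeomorphic.
\end{corollary}
\begin{proof}
The manifolds are aspherical and their fundamental groups are in
$\mathcal L$. This gives the first claim. These groups satisfy the
Farrell--Jones conjectures \cite{BFL}. So in dimensions at least $5$,
homotopy equivalent manifolds of this kind are homeomorphic \cite{BL}.
\end{proof}

\subsection{Remarks on the algorithm}

\begin{remark}
Membership in $\mathcal L$ was used only to obtain a frame and to prove
Lemma~\ref{Dichotomy}, which is vacuous when $t=0$. So the Main Theorem
also holds for all groups that are virtually an extension of a PF group
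by a rigid lattice, whatever the action and the extension class. By
\cite{Levitt}, `rigid' cannot be dropped from this statement.
\end{remark}

\begin{remark}
The algorithm rests on unbounded searches. We give no complexity bound,
and do not claim that it is practical. We also do not treat
$S$-arithmetic groups, whose radicals need not be finitely generated.
\end{remark}

\end{document}
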